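\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Greek letter families at every height}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every prime $p$ and every $n$, we show that the Greek letter element
$\alpha_t^{(n)}$ is a permanent cycle in the Adams--Novikov spectral
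sequence when $t$ is large and $p$-adically close to $1/(p-1)$.  If
$p>n$, the resulting homotopy classes are nonzero, even
$K(n)$-locally.  Thus the stable homotopy groups of spheres contain an
infinite $v_n$-periodic family for every $n$ and every prime $p>n$.  No
Smith--Toda complex is needed.  The classes come from the fundamental
class of $K(\Z/p,n)$, whose Morava $E$-homology is a sum of copies of a
top local cohomology module.
\end{abstract}

\maketitle

\section*{Introduction}

Chromatic homotopy theory predicts that the stable homotopy groups of
spheres are organized into periodic families, with one kind of
periodicity for each $n$.  The prediction comes from algebra.  Fix a
prime $p$, let $BP_*=\Z_{(p)}[v_1,v_2,\dotsc]$, and put $v_0=p$ and
$I_n=(v_0,\dotsc,v_{n-1})$.  The short exact sequences of
$BP_*BP$-comodules
\[
0\to\Sigma^{|v_i|}BP_*/I_i\xrightarrow{v_i}BP_*/I_i\to BP_*/I_{i+1}\to0
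\]
have connecting homomorphisms $\delta_i$, and the $n$th \textbf{Greek
letter elements} are
\[
\alpha^{(n)}_t=\delta_0\delta_1\dotsb\delta_{n-1}(v_n^t)\in
\Ext^{n,*}_{BP_*BP}(BP_*,BP_*),\qquad t>0 .
\]
If we put
\[
r=2(p^n-1)/(p-1),
\]
then $\alpha_t^{(n)}$ lies in the stem $t|v_n|+n-r$ of the
Adams--Novikov $E_2$-term.  For $n=1,2,3$ these are the elements
$\alpha_t$, $\beta_t$ and $\gamma_t$.  They give nonzero homotopy classes
when $p\geq3$, $p\geq5$ and $p\geq7$ respectively, by the work of Adams,
Smith, Toda, and Miller--Ravenel--Wilson;
see~\cite{mrw} and~\cite[Section~1.3]{green}.

These elements belong to the theory of local cohomology of comodules
developed by Hovey and Strickland~\cite{hs-local}.  Let $C_{n-1}X$ be the
fiber of $X\to L_{n-1}X$.  Their spectral sequence computes
$BP_*C_{n-1}X$ from the local cohomology of $BP_*X$ at $I_n$, and for the
sphere it recovers Ravenel's isomorphism
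\[
BP_*C_{n-1}S^0\cong\Sigma^{-n}BP_*/I_n^\infty .
\]
The class $v_n^t/pv_1\dotsb v_{n-1}$ is a primitive in this comodule.  To
obtain a periodic family from it, one must show that it is spherical, and
that its image in $\pi_*S^0$ is not zero.  In this paper we solve both
problems, for $t$ in an arithmetic progression.  The solution of the
first is valid at all primes.

\begin{main}\label{main-A}
Let $p$ be any prime and let $n\geq1$.  For every sufficiently large $M$
there are
\begin{enumerate}
\item[(1)] a finite spectrum $F$ of type $n$, with a $v_n$-self map $v$
of degree $p^M|v_n|$,
\item[(2)] a positive integer $t_0$ with $(p-1)t_0\equiv1\pmod{p^M}$, and
\item[(3)] maps $y\colon S^{t_0|v_n|+n-r}\to F$ and $q\colon F\to S^0$,
\end{enumerate}
such that, for all $m\geq0$, the composite $qv^my$ is represented by
$\alpha^{(n)}_{t_0+mp^M}$.  In particular, $\alpha_t^{(n)}$ is a
permanent cycle for all large $t$ with $(p-1)t\equiv1\pmod{p^M}$.
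\end{main}

The solution of the second needs only that the prime exceed the height.

\begin{main}\label{main-B}
Suppose that $p>n$ and that $M$ is sufficiently large.
\begin{enumerate}
\item[(1)] If $t>0$ and $(p-1)t\equiv1\pmod{p^M}$, then
$\alpha_t^{(n)}\neq0$.
\item[(2)] Each of the classes $qv^my$ of Theorem~\ref{main-A} has nonzero
image in $\pi_*L_{K(n)}S^0$, and zero image in $\pi_*L_{n-1}S^0$.
\end{enumerate}
Hence $\pi_*S^0$ contains an infinite $v_n$-periodic family, and the
$n$th layer of its chromatic filtration is infinite.
\end{main}

The classical way to realize Greek letter elements is to construct a
Smith--Toda complex $V(n)$, with $BP_*V(n)=BP_*/I_{n+1}$.  For fifty
years this was possible only for $n\leq3$.  A recent
preprint~\cite{openai} constructs $V(n)$, for each $n$, at some prime
depending on $n$; we do not use it.  That method cannot give the range of
Theorem~\ref{main-B}, because Nave~\cite{nave} proved that $V(n)$ does
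not exist when $7\leq p<2n$.  On the algebraic side, the nontriviality of
the $\gamma_t$ is a main result of~\cite{mrw}, and Wang and
Zheng~\cite{wang-zheng} studied analogues of the $\alpha_t^{(n)}$ with
$t<p$ in the classical Adams $E_2$-term.  We know of no earlier proof
that there are nonzero $v_n$-periodic families in $\pi_*S^0$ for all $n$.
Our results also give infinite $\gamma$-families at $p=3$ and $p=5$
(Corollary~\ref{cor-gamma}).

We should be clear about what is left open.  We do not prove that the
classes of Theorem~\ref{main-A} are nonzero when $p\leq n$, except when
$p=n=3$.  We also have no bound for $M$.

Our substitute for $V(n-1)$ is the space $K(\Z/p,n)$.  Ravenel and
Wilson~\cite{rw} showed that the annihilator of its fundamental class in
$BP$-homology is exactly $I_n$, and this class is certainly spherical.
To move it to the sphere we prove the following theorem.

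\begin{main}\label{main-C}
There are a generalized Moore spectrum $V$ of type $n$, with a
$v_n$-self map $v$, and an integer $N$ such that
\[
v^{-1}V\wedge\Sigma^\infty K(\Z/p,n)\simeq
\bigvee_{j=1}^{p-1}\Sigma^{jp^Nr}v^{-1}V .
\]
\end{main}

After $K(n)$-localization, such a statement belongs to the theory of
$p$-adic spheres of Hopkins, Mahowald and Sadofsky~\cite{hms}, and is
close to the work of Westerland~\cite{westerland}.  That would not be
enough for us.  The telescope conjecture is false~\cite{bhls}, and there
is no general way to lift a $K(n)$-local class to a finite complex.
Carmeli, Schlank and Yanovski~\cite{csy-cyclotomic} showed that the
summands of $K(\Z/p,n)$ are invertible telescopically.  We identify these
summands with spheres, using their associated Kummer extension and the
symmetric group idempotents of Jeff Smith~\cite[Appendix~C]{orange}.  We
understand that Burklund, Clausen and Levy have announced a comparison of
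the $T(n)$-local and $K(n)$-local Galois theories, which should also give
this step; our proof is independent of it.

The number $1/(p-1)$ appears for a second reason in the proof of
Theorem~\ref{main-B}.  As $t$ tends $p$-adically to $1/(p-1)$, the
internal degree of $\alpha_t^{(n)}$ tends to $2n$.  By a theorem of Gross
and Hopkins, this is the weight of the top differential forms on
Lubin--Tate space.  The connecting homomorphisms then become residue maps,
and $\alpha_t^{(n)}$ becomes a power of a Chern class multiplied by the
logarithm of the determinant.  This is a local version of the familiar
calculation of the class of the supersingular locus by Hasse invariants.
The value of the resulting cocycle on a suitable $n$-torus is a unit
times $n!$.

Throughout the paper $p$ and $n\geq1$ are fixed, spectra are $p$-local,
and $DX$ is the Spanier--Whitehead dual of $X$.  We write $E$ for the
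Morava $E$-theory of the Honda formal group of height $n$ over
$k=\F_{p^n}$, and $G$ for the extended Morava stabilizer group.  Thus
\[
E_*=W(k)[[u_1,\dotsc,u_{n-1}]][u^{\pm1}],\qquad |u|=2,
\]
with $v_i=u_iu^{p^i-1}$ for $0<i<n$ and $v_n=u^{p^n-1}$.

\section{Moore spectra and Greek letter elements}\label{sec-moore}

In this section we choose the finite spectrum of Theorem~\ref{main-A},
and reduce that theorem to the construction of one element in a
telescope.  We will need a symmetric monoidal category of modules over
this telescope, so we use Moore spectra with some commutativity.

\begin{definition}\label{defn-moore}
A \textbf{Moore ring} is the last term $V=V_n$ of a sequence
$S^0=V_0,V_1,\dotsc,V_n$ with the following properties.  Each $V_i$ is an
$\bE_{n+4-i}$-ring.  For $i<n$, the ring $V_{i+1}$ is a $V_i$-algebra
whose underlying module is $V_i/w_i$, where $w_i\in\pi_*V_i$ has
$BP$-Hurewicz image $v_i^{a_i}$ for some $a_i>0$.
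\end{definition}

Thus $V$ is an $\bE_4$-ring of type $n$, and $BP_*V_i=BP_*/J_i$, where
$J_i=(v_0^{a_0},\dotsc,v_{i-1}^{a_{i-1}})$.  We write $J=J_n$.

Suppose that $V_i$ has been constructed and that $i>0$.  The periodicity
theorem~\cite{hopkins-smith} gives a self map of $V_i$ that induces a
$p$-power of $v_i$ on $K(i)_*V_i$.  Composing it with the unit gives an
element $w\in\pi_*V_i$, whose Hurewicz image is congruent to that power
of $v_i$ modulo $I_i$.  The ideal $I_i/J_i$ is nilpotent and contains
$p$.  So, after raising $w$ to a $p$-power, its Hurewicz image is exactly
a $p$-power of $v_i$.  Multiplication by $w$ is then a $v_i$-self map.
When $i=0$ we take $w=p$.

\begin{lemma}\label{lem-moore}
Suppose $X$ is $T(i)$-acyclic for all $i<n$, and $\iota\in\pi_dX$.  Then
there are a Moore ring $V$ and an element $x\in\pi_d(DV\wedge X)$ that is
sent to $\iota$ by the dual $q\colon DV\to S^0$ of the unit.
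\end{lemma}

\begin{proof}
We use the following theorem of Burklund~\cite{burklund}.  If $R$ is an
$\bE_{m+1}$-ring with $m\geq2$, and $w\in\pi_*R$ has even degree, then
$R/w^a$ admits an $\bE_m$-$R$-algebra structure for all sufficiently
large even $a$.

Suppose that $i<n$ and that $\iota$ has been extended to a map
$x_i\colon\Sigma^dV_i\to X$.  Choose $w$ as above.  Since $X$ is
$T(i)$-acyclic, $w^{-1}DV_i\wedge X=0$.  Hence $x_iw^a=0$ for large $a$,
and $x_i$ extends over $V_i/w^a$.  We take $a$ even and large enough for
Burklund's theorem, and put $w_i=w^a$.
\end{proof}

The next lemma explains how homotopy classes of $DV$ give Greek letter
elements.

\begin{lemma}\label{lem-greek}
Let $V$ be a Moore ring.
\begin{enumerate}
\item[(a)] The comodule $BP_*DV$ is a suspension of $BP_*/J$.  The
elements killed by $I_n$ form a copy of $BP_*/I_n$, generated by a
primitive $\sigma$ of degree $n-r$.
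\item[(b)] If $y\in\pi_*DV$ has Hurewicz image $v_n^t\sigma$ with $t>0$,
then $qy$ is represented by $\pm\alpha_t^{(n)}$, with a sign independent
of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are cofiber sequences
\[
DV_{i+1}\to DV_i\xrightarrow{w_i}\Sigma^{-|w_i|}DV_i ,
\]
and $w_i$ acts on $BP_*DV_i$ as $v_i^{a_i}$.  By induction on $i$, the
comodule $BP_*DV_i$ is a suspension of $BP_*/J_i$, and the map
$DV_{i+1}\to DV_i$ is zero in $BP$-homology.  The associated short exact
sequence is a suspension of
\begin{equation}\label{eq-J}
0\to\Sigma^{|w_i|}BP_*/J_i\xrightarrow{v_i^{a_i}}BP_*/J_i\to
BP_*/J_{i+1}\to0 .
\end{equation}
Multiplication by $\prod_{j<i}v_j^{a_j-1}$ identifies $BP_*/I_i$ with the
subcomodule of $BP_*/J_i$ killed by $I_i$.  The generator of $BP_*DV$ has
degree $-n-\sum|w_i|$, so $\sigma$ has degree $-n-\sum_{i<n}|v_i|=n-r$.
This proves part~(a).

By the geometric boundary theorem~\cite[Theorem~2.3.4]{green}, the class
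$qy$ is represented, up to sign, by the image of $v_n^t\sigma$ under the
$n$ connecting homomorphisms of the sequences~\eqref{eq-J}.  The
inclusions above, together with multiplication by $v_i^{a_i-1}$ on the
middle term, map the sequence defining $\delta_i$ into~\eqref{eq-J}.
Part~(b) follows by naturality.
\end{proof}

For a Moore ring $V$, we fix an element $v\in\pi_*V$ whose Hurewicz image
is $v_n^{p^M}$, and we put
\[
T=v^{-1}V=L_n^fV .
\]
This is again an $\bE_4$-ring.  Replacing $v$ by its $p$-powers, we can
give $M$ any sufficiently large value without changing $T$.

\begin{proposition}\label{prop-reduction}
Suppose that $N\geq M$, and that there is an element of
$\pi_{n-p^Nr}(v^{-1}DV)$ whose image in $E_*DV$ is nonzero and is killed
by $I_n$.  Then the conclusion of Theorem~\ref{main-A} holds for this
$M$, with $F=DV$.
\end{proposition}

\begin{proof}
For large $m_0$, the product of the given element with $v^{m_0}$ comes
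from an element $y\in\pi_*DV$.  Let $h\in BP_*DV$ be the Hurewicz image
of $y$.  It is a nonzero primitive, so $I_nh$ is a subcomodule.  By
Landweber exactness, $E_*\otimes_{BP_*}I_nh=0$, which means that $I_nh$
is $v_n$-torsion~\cite[Section~1]{hs-local}.  As $BP_*/J$ has no
$v_n$-torsion, $I_nh=0$.

The primitives of $BP_*/I_n$ are $\F_p[v_n]$, so $h=cv_n^{t_0}\sigma$ for
some $c\in\F_p^\times$.  Comparing degrees gives
\[
t_0=m_0p^M-\frac{p^N-1}{p-1},
\]
and so $(p-1)t_0\equiv1\pmod{p^M}$.  We may assume that $t_0>0$.  The
Hurewicz image of $v^my$ is $cv_n^{t_0+mp^M}\sigma$.  Now multiply $y$ by
a suitable integer prime to $p$ and apply Lemma~\ref{lem-greek}.
\end{proof}

\section{Invertible modules over a telescope}\label{sec-invertible}

Fix a Moore ring $V$, with telescope $T$.  Our aim here is a criterion for
an invertible $T$-module to be trivial that refers only to Morava
$E$-theory.

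Let $\cK$ be the homotopy category of perfect $T$-modules.  Since $T$ is
an $\bE_4$-ring, this is a rigid, idempotent complete tensor triangulated
category.  Let $\cK_E$ be the corresponding category for the ring
$E\wedge T$, whose homotopy is the graded local ring $E_*/J$.  The functor
$X\mapsto E\wedge X$ is exact and symmetric monoidal from $\cK$ to
$\cK_E$.  For $X\in\cK$, the group $\pi_*(E\wedge E\wedge X)$ consists of
the continuous functions from $G$ to $E_*X$~\cite{devinatz-hopkins}.  So
an element of $E_*X$ is $G$-invariant exactly when its two images in
$\pi_*(E\wedge E\wedge X)$ agree.

\begin{theorem}\label{thm-picard}
Suppose that $Y\in\cK$, that $Y^{\otimes(p-1)}\cong T$, and that $E_*Y$
is a free $E_*/J$-module on one $G$-invariant generator $b\in E_0Y$.
Then $Y\cong T$.
\end{theorem}

The proof requires two lemmas.  To state the first, recall that a
commutative ring object $R$ in $\cK$ is \textbf{separable} if its
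multiplication has a bimodule section.  In that case the $R$-modules in
$\cK$ form a tensor triangulated category $\cK_R$, in which a triangle is
distinguished exactly when it is distinguished in
$\cK$~\cite{balmer-separable,balmer-degree}.  Every object of $\cK_R$ is a
retract of a module $R\otimes X$, so $\cK_R$ is rigid.  The case $R=T$ is
allowed.  We write $\langle X\rangle$ for the thick ideal generated by
$X$.

\begin{lemma}\label{lem-nilpotence}
Let $R$ be a separable commutative ring object in $\cK$.
\begin{enumerate}
\item[(a)] A map $f\colon R\to X$ in $\cK_R$ with $E_*f=0$ is tensor
nilpotent.
\item[(b)] If $X\in\cK_R$ and $E_*X=0$, then $X=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $f$ as an element of the homotopy of the ring spectrum
$B=\bigvee_jX^{\otimes_Rj}$.  As $B$ is a $T$-module, $K(m)_*B=0$ for all
$m\neq n$, including $m=\infty$.  The image of $f$ in $K(n)_*B$ vanishes
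because its image in $E_*B$ does.  So $f$ is nilpotent by the nilpotence
theorem of~\cite{hopkins-smith}, which proves part~(a).

For part~(b), apply part~(a) to the coevaluation map of $X$.  This shows
that a tensor power of $X$ is zero.  Since $X$ is a retract of
$X\otimes X^\vee\otimes X$, it follows that $X=0$.
\end{proof}

The second lemma is a form of Jeff Smith's
construction~\cite[Appendix~C]{orange}.

\begin{lemma}\label{lem-smith}
For each $w\geq1$ there are an integer $s$ and an idempotent
$e\in\F_p[\Sigma_s]$ such that $e(\F_p^w)^{\otimes s}\neq0$ and
$e(\F_p^{w-1})^{\otimes s}=0$.
\end{lemma}

\begin{proof}
Let $\lambda=(w,w-1,\dotsc,1)$, a $p$-regular partition of
$s=w(w+1)/2$.  Let $e$ be a primitive idempotent belonging to the simple
module $D^\lambda$, so that $eL\neq0$ exactly when $D^\lambda$ is a
composition factor of $L$.  The module $(\F_p^d)^{\otimes s}$ is a sum of
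copies of the permutation modules $M^\mu$, where $\mu$ runs through the
partitions with at most $d$ parts.  The module $D^\lambda$ occurs in
$M^\lambda$, and it occurs in $M^\mu$ only if $\lambda$ dominates
$\mu$~\cite[Section~12]{james}.  This forces $\mu$ to have at least $w$
parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-picard}]
There is nothing to prove if $p=2$, so assume that $p$ is odd.  The
element $p$ is nilpotent in $\pi_0T$.  Thus the group
$\mu\subset\Z_p^\times$ of $(p-1)$st roots of unity acts on all the
morphism groups below, and the difference of two distinct elements of
$\mu$ acts invertibly.

We begin by constructing a ring $R$.  The module $Y$ is invertible, so the
twist map of $Y\otimes Y$ is an element $\epsilon\in\pi_0T$ with
$\epsilon^2=1$.  Its image in $E_0/J$ is $1$, because $b$ has even
degree.  So $\epsilon-1$ is nilpotent by Lemma~\ref{lem-nilpotence}, and
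hence $\epsilon=1$.  Choose an isomorphism
$\theta\colon Y^{\otimes(p-1)}\to T$.  The element
$\theta(b^{\otimes(p-1)})$ is a $G$-invariant unit of $E_0/J$, so its
reduction modulo $I_n$ lies in $\F_p^\times$.  After multiplying $\theta$
by an element of $\mu$, it lies in the finite $p$-group $1+I_n/J$.  It
has a unique $(p-1)$st root there, and this root is invariant.  Dividing
$b$ by it, we can arrange that $\theta(b^{\otimes(p-1)})=1$.

The symmetric groups act trivially on the tensor powers of $Y$.  So
$\theta$ makes
\[
R=T\oplus Y\oplus\dotsb\oplus Y^{\otimes(p-2)}
\]
into a commutative ring object, which is separable because $p-1$ is
invertible.  We have $E_*R=(E_*/J)[b]/(b^{p-1}-1)$.  Thus $E\wedge R$ is
a product of copies of $E\wedge T$ indexed by $\mu$, and we obtain exact
symmetric monoidal functors
\[
\Phi_\xi\colon\cK_R\to\cK_E\qquad(\xi\in\mu)
\]
by setting $b=\xi$.  The functor $E\wedge(-)$ is the sum of the
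$\Phi_\xi$.  We will show that the decomposition of $E\wedge R$ comes
from a decomposition of $R$.

The homology theory $E_*$ is a filtered colimit of theories represented by
finite spectra $C$ with only even cells~\cite[Section~2]{hs-morava}.  We
can therefore choose one such $C$, together with lifts
\[
\eta\in\pi_0C,\qquad \tilde b\in\pi_0(C\wedge Y)
\]
of $1\in\pi_0E$ and of $b$.  Because $b$ is invariant, the Hurewicz image
of $\tilde b$ and the element $\eta\otimes b$ of $E_*C\otimes_{E_*}E_*Y$
have the same image in $E_*E\otimes_{E_*}E_*Y$.  After enlarging $C$, we
can assume that they are equal.  The module $E_*C$ is free on some number
$w$ of even generators.  The Hurewicz image of $\eta$ is part of a basis,
since the map $E\wedge C\to E\wedge E\to E$ sends it to $1$.

For $\xi\in\mu$, let $f_\xi\colon R\to C\wedge R$ be the $R$-module map
determined by $\tilde b-\xi\eta\in\pi_0(C\wedge R)$, and let $D_\xi$ be
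its cofiber in $\cK_R$.  By construction
\[
\Phi_{\xi'}(f_\xi)=(\xi'-\xi)\eta .
\]
If $\xi'\neq\xi$, it follows that $\Phi_{\xi'}(D_\xi)$ is free on $w-1$
even generators.  On the other hand, $\Phi_\xi(D_\xi)$ is free on $w$ even
generators and one odd generator.

Take $e$ as in Lemma~\ref{lem-smith}, and lift it to an idempotent of
$\Z_p[\Sigma_s]$.  Put
\[
X_\xi=eD_\xi^{\otimes_Rs} .
\]
Each $\Phi_{\xi'}(X_\xi)$ is a retract of a free module over a graded
local ring, so it is free, and its rank can be computed modulo $I_n$.  By
the choice of $e$, it is zero for $\xi'\neq\xi$ and nonzero for
$\xi'=\xi$.

Let $X=X_1$ and $X'=\bigoplus_{\xi\neq1}X_\xi$.  Then $X\otimes_RX'=0$ by
Lemma~\ref{lem-nilpotence}(b).  Now let $\phi\colon P\to R$ be the fiber
of the coevaluation map of $X\oplus X'$.  Every $\Phi_\xi(X\oplus X')$ is
a nonzero free module, so its coevaluation map is split injective and
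$\Phi_\xi(\phi)=0$.  Applying Lemma~\ref{lem-nilpotence}(a) to the dual of
$\phi$, we see that some tensor power of $\phi$ is zero.  The cofiber of
that power lies in $\langle X\oplus X'\rangle$ and has $R$ as a retract.
Hence $\langle X\oplus X'\rangle=\cK_R$.

By rigidity, there are no nonzero maps in either direction between
$\langle X\rangle$ and $\langle X'\rangle$.  So every object of $\cK_R$ is
the sum of an object of $\langle X\rangle$ and an object of
$\langle X'\rangle$.  Applied to $R$, this gives an idempotent in
$\pi_0R$ that is sent to $1$ by $\Phi_1$ and to $0$ by the other
$\Phi_\xi$.  Its image in $E_0R$ must be
\[
\frac1{p-1}\bigl(1+b+\dotsb+b^{p-2}\bigr).
\]
Taking the component in $\pi_0Y$, we find a map $T\to Y$ whose Hurewicz
image is $b/(p-1)$.  Its cofiber has no $E$-homology, so it is an
isomorphism by Lemma~\ref{lem-nilpotence}(b).
\end{proof}

\section{The space $K(\Z/p,n)$}\label{sec-em}

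We now apply Theorem~\ref{thm-picard} to a summand of
$K=\Sigma^\infty K(\Z/p,n)$, and so prove Theorems~\ref{main-A}
and~\ref{main-C}.  Let $\iota\in\pi_nK\cong\Z/p$ be the fundamental class.
The facts that we need about $K$ are collected in the following theorem.

\begin{theorem}\label{thm-known}
\begin{enumerate}
\item[(a)] The Pontryagin ring $K(n)_*K(\Z/p,n)$ is
\[
K(n)_*[a]/(a^p+(-1)^nv_na),
\]
where $a$ is a coalgebra primitive of degree $r$.
\item[(b)] The annihilator of the Hurewicz image of $\iota$ in $BP_*K$ is
$I_n$.
\item[(c)] The spectrum $K$ is $T(i)$-acyclic for $i<n$, and it is
dualizable in the $T(n)$-local category.
\end{enumerate}
\end{theorem}

Parts~(a) and~(b) are due to Ravenel and Wilson~\cite{rw}; for $p=2$ see
the appendix of~\cite{johnson-wilson}.  Part~(c) is proved by Carmeli,
Schlank and Yanovski~\cite{csy-ambi}.

The group $\F_p^\times$ acts on $K$, and splits it as a wedge
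$Z_1\vee\dotsb\vee Z_{p-1}$, where the action on $Z_j$ is by the $j$th
power of the Teichm\"uller character.  An element $c\in\F_p^\times$ sends
the primitive $a$ to $ca$.  Therefore $K(n)_*Z_j$ is free on $a^j$.  It
also sends $\iota$ to $c\iota$, so $\iota\in\pi_nZ_1$.  We write $Z=Z_1$.
The Pontryagin product, composed with the inclusions and projections of
these summands, gives maps
\begin{equation}\label{eq-products}
Z^{\wedge j}\to Z_j\quad(1\leq j\leq p-1),\qquad Z^{\wedge p}\to Z .
\end{equation}
All of these are $K(n)$-equivalences, by Theorem~\ref{thm-known}(a).

The $E$-homology of $Z$ is a top local cohomology module.

\begin{lemma}\label{lem-local}
We have $L_{K(n)}(E\wedge Z)\simeq\Sigma^rE$ and
$E_*Z\cong\Sigma^{r-n}E_*/I_n^\infty$.  In particular, $E_*Z$ is an
injective graded $E_*$-module.
\end{lemma}

\begin{proof}
The first statement holds because $K(n)_*Z$ is free on one even
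generator~\cite[Section~8]{hs-morava}.  The spectrum $E\wedge Z$ is
$E(n)$-local and $E(n-1)$-acyclic, and $C_{n-1}$ inverts
$K(n)$-equivalences between $E(n)$-local spectra.  So
\[
E\wedge Z\simeq C_{n-1}(E\wedge Z)\simeq\Sigma^rC_{n-1}E .
\]
The homotopy of $C_{n-1}E$ is $\Sigma^{-n}E_*/I_n^\infty$, by the
calculation of $BP_*C_{n-1}S^0$ recalled in the introduction and Landweber
exactness.  This module is injective because $E_0$ is a regular local ring
with maximal ideal $I_n$.
\end{proof}

By Lemma~\ref{lem-moore} and Theorem~\ref{thm-known}(c), we can choose a
Moore ring $V$ and a lift $x\in\pi_n(DV\wedge Z)$ of $\iota$.  We use this
$V$, and its telescope $T$, from now on.

\begin{lemma}\label{lem-x}
The Hurewicz image $\bar x\in E_n(DV\wedge Z)$ is nonzero and is killed by
$I_n$.
\end{lemma}

\begin{proof}
Since $E_*Z$ is injective, the universal coefficient theorem gives
\[
E_*(DV\wedge Z)\cong\Hom_{E_*}(E_*/J,E_*Z),
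\]
and the map to $E_*Z$ induced by $q$ is evaluation at $1$.  This map is
injective, and it sends $\bar x$ to the Hurewicz image of $\iota$.  By
Theorem~\ref{thm-known}(b) and Landweber exactness, that element generates
a copy of $E_*/I_n$.
\end{proof}

\begin{proposition}\label{prop-sphere}
For all sufficiently large $N$ there is an equivalence of $T$-modules
$T\wedge Z\simeq\Sigma^{p^Nr}T$.
\end{proposition}

\begin{proof}
Put $Y_0=T\wedge Z$.  Every $T$-module is $T(n)$-local, so
Theorem~\ref{thm-known}(c) shows that $Y_0$ is a dualizable $T$-module.
Thus $Y_0\in\cK$.  By Lemma~\ref{lem-local}, the module $E_*Y_0$ is free
of rank one over $E_*/J$.  The evaluation map $Y_0^\vee\otimes Y_0\to T$
is therefore an isomorphism on $E$-homology, and hence an isomorphism by
Lemma~\ref{lem-nilpotence}(b).  So $Y_0$ is invertible.  In the same way,
the last map in~\eqref{eq-products} gives $Y_0^{\otimes p}\cong Y_0$.  It
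follows that $Y_0^{\otimes(p-1)}\cong T$, and that
$Y_0^{\otimes p^N}\cong Y_0$ for all $N$.

We have an isomorphism of $G$-modules
\[
E_*(DV\wedge Z)\cong E_*DV\otimes_{E_*/J}E_*Y_0 .
\]
The elements killed by $I_n$ form the submodule
$\sigma\otimes(E_*Y_0/I_n)$, where $\sigma$ is the invariant class of
degree $n-r$ from Lemma~\ref{lem-greek}.  The element $\bar x$ is
invariant.  So Lemma~\ref{lem-x} shows that $E_*Y_0/I_n$ has a nonzero
invariant element of degree $r$.  Lift it to a generator
$b_0\in E_rY_0$.  For $g\in G$, the ratio $g(b_0)/b_0$ lies in the finite
$p$-group $1+I_n/J$.  Thus, for large $N$, the element
$b_0^{\otimes p^N}$ is an invariant generator of
$E_*(Y_0^{\otimes p^N})\cong E_*Y_0$.

Take such an $N$ with $N\geq M$, and put $Y=\Sigma^{-p^Nr}Y_0$.  Then
$E_*Y$ has an invariant generator in degree $0$.  Moreover
\[
Y^{\otimes(p-1)}\cong\Sigma^{-p^N|v_n|}T\cong T ,
\]
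where the second isomorphism is multiplication by a power of $v$.  Now
apply Theorem~\ref{thm-picard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-C}]
Each $T\wedge Z_j$ lies in $\cK$.  By~\eqref{eq-products} and
Lemma~\ref{lem-nilpotence}(b), it is isomorphic to
$(T\wedge Z)^{\otimes j}$, which is $\Sigma^{jp^Nr}T$ by
Proposition~\ref{prop-sphere}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-A}]
Take $N\geq M$ as in Proposition~\ref{prop-sphere}.  We have equivalences
\[
v^{-1}DV\wedge Z\simeq v^{-1}DV\otimes_T(T\wedge Z)\simeq
\Sigma^{p^Nr}v^{-1}DV .
\]
These carry $x$ to an element of $\pi_{n-p^Nr}(v^{-1}DV)$.  Inverting $v$
does not change $E$-homology, so by Lemma~\ref{lem-x} the image of this
element in $E_*DV$ is nonzero and is killed by $I_n$.  The theorem follows
from Proposition~\ref{prop-reduction}.
\end{proof}

\section{Comparison with differential forms}\label{sec-forms}

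This section is purely algebraic, and contains the proof of
Theorem~\ref{main-B}(1).  We map $\alpha_t^{(n)}$ to the cohomology of the
stabilizer group, reduce modulo $I_n$, and evaluate on a torus.

Let $S\subset G$ be the pro-$p$ group of strict automorphisms of the Honda
formal group.  The Frobenius endomorphism $\Pi$ satisfies $\Pi^n=p$, and
the elements
\[
\gamma_l=1+\Pi^l\in S\qquad(1\leq l\leq n)
\]
commute.  They define a homomorphism from the discrete group
$\Gamma=\Z^n$ to $S$, and we regard every $S$-module as a $\Gamma$-module.
The determinant (that is, the reduced norm) maps $S$ to $1+p\Z_p$, and
$\det\gamma_n=(1+p)^n$.

For $g\in S$, put $j(g)=g(u)/u$.  This lies in $1+I_n\subset E_0$, so it
can be raised to $p$-adic powers.  For $\lambda\in\Z_p$, let
$\omega^\lambda$ be $E_0$ with the action
$g*f=j(g)^\lambda g(f)$.  If $\lambda$ is an integer, this is
$E_{2\lambda}$.  Put $u_0=p$.  As $v_i$ is invariant modulo $I_i$, we have
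\begin{equation}\label{eq-ui}
g(u_i)\equiv u_i\,j(g)^{1-p^i}\pmod{I_i}\qquad(0\leq i<n).
\end{equation}
So, with $\lambda_0=\lambda$ and $\lambda_{i+1}=\lambda_i+p^i-1$, there
are exact sequences of $S$-modules
\begin{equation}\label{eq-omega}
0\to\omega^{\lambda_i}/I_i\xrightarrow{u_i}\omega^{\lambda_{i+1}}/I_i\to
\omega^{\lambda_{i+1}}/I_{i+1}\to0 .
\end{equation}
We again write $\delta_i$ for their connecting homomorphisms.  Every
$\omega^\lambda/I_n$ is the trivial module $k$.  Define
\[
A(\lambda)\in H^n(\Gamma;k)
\]
to be the reduction modulo $I_n$ of
$\delta_0\dotsb\delta_{n-1}(1)\in H^n(\Gamma;\omega^\lambda)$.

There is a natural map from $\Ext_{BP_*BP}(BP_*,L)$ to the cohomology of
$G$ with coefficients in $E_*\otimes_{BP_*}L$, compatible with connecting
homomorphisms.  After restriction to $\Gamma$ and reduction modulo $I_n$,
it sends $\alpha_t^{(n)}$ to $A(\lambda(t))$, where
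\begin{equation}\label{eq-weight}
\lambda(t)=t(p^n-1)-\sum_{i<n}(p^i-1)
=n+\frac{p^n-1}{p-1}\bigl((p-1)t-1\bigr).
\end{equation}

\begin{lemma}\label{lem-continuous}
The function $A\colon\Z_p\to H^n(\Gamma;k)$ is locally constant.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on the continuous functions $f\colon\Z_p\to E_0$ by
$(g*f)(\lambda)=j(g)^\lambda g(f(\lambda))$, and similarly for the other
terms in~\eqref{eq-omega}.  The resulting sequences are still exact,
because the injections in~\eqref{eq-omega} are closed embeddings and the
surjections have continuous sections.  Carrying out the construction of
$A$ with these modules gives a class in $H^n(\Gamma;C(\Z_p,k))$ whose
value at $\lambda$ is $A(\lambda)$.  Since $\Z$ has a finite free
resolution over $\Z\Gamma$, this group is $C(\Z_p,H^n(\Gamma;k))$.
\end{proof}

In view of~\eqref{eq-weight}, it remains to calculate $A(n)$.  Let
$\Omega^i$ be the module of continuous $i$-forms on $E_0$ over $W(k)$.
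Gross and Hopkins~\cite{hopkins-gross} (see also~\cite{strickland})
constructed an isomorphism of $S$-equivariant $E_0$-modules
\begin{equation}\label{eq-gh}
\omega^n\cong\Omega^{n-1}\otimes\psi ,
\end{equation}
where the character $\psi$ is $\det$ or $\det^{-1}$, according to one's
conventions.  The choice makes no difference to us.  Define
\[
\zeta(g)=\frac{\psi(g)-1}{p}\bmod p,\qquad c(g)=\dlog j(g)\in\Omega^1 .
\]
Then $\zeta$ is a homomorphism $S\to\F_p$, and $c$ is a $1$-cocycle.  Using
the cup product and the exterior product together, we obtain $i$-cocycles
$c^i$ with values in $\Omega^i$.

\begin{proposition}\label{prop-chern}
Identify $\Omega^{n-1}/I_n$ with $k$ by means of
$du_1\wedge\dotsb\wedge du_{n-1}$.  Then $A(n)$ is a nonzero scalar
multiple of the reduction of $\zeta\cup c^{n-1}$ modulo $I_n$.
\end{proposition}

\begin{proof}
For $1\leq i\leq n$, let $\Omega_i$ be the module of forms of top degree
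$n-i$ on the ring $E_0/I_i=k[[u_i,\dotsc,u_{n-1}]]$.  In particular,
$\Omega_n=k$.  For $i<n$ the divisor $u_i=0$ is $S$-invariant, so we have
an equivariant residue sequence
\[
0\to\Omega_i\to u_i^{-1}\Omega_i\to\Omega_{i+1}\to0 .
\]
As $\psi\equiv1\pmod p$, the isomorphism~\eqref{eq-gh} identifies
$\omega^n/p$ with $\Omega_1$.  Take $\lambda=n$, and suppose that
$\omega^{\lambda_i}/I_i$ has been identified with $\Omega_i$.  Division by
$u_i$ then identifies the sequence~\eqref{eq-omega} with the residue
sequence, and so identifies $\omega^{\lambda_{i+1}}/I_{i+1}$ with
$\Omega_{i+1}$.  At the last stage, the element $1$ corresponds to a
nonzero scalar.

We claim that $\delta_i[c^{n-i-1}]=[c^{n-i}]$ for $1\leq i<n$.  The
cochain $\dlog u_i\cup c^{n-i-1}$ takes values in $u_i^{-1}\Omega_i$, and
its residue is $c^{n-i-1}$.  By~\eqref{eq-ui}, the coboundary of the
$0$-cochain $\dlog u_i$ is $(1-p^i)c=c$.  Since $c^{n-i-1}$ is a cocycle,
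the claim follows.  Thus $\delta_1\dotsb\delta_{n-1}(1)$ is a nonzero
scalar multiple of $[c^{n-1}]\in H^{n-1}(\Gamma;\omega^n/p)$.

To apply $\delta_0$, note that $c^{n-1}$ is defined integrally, and is a
cocycle with values in $\Omega^{n-1}$.  Regarded as a cochain with values
in $\Omega^{n-1}\otimes\psi$, it has coboundary $(\psi-1)\cup c^{n-1}$.
Dividing by $p$ and reducing modulo $I_n$ completes the proof.
\end{proof}

We now need to know $c$ to first order.  Let $\fm=I_n/p$, so that
$\Omega^1/I_n=\fm/\fm^2$.  Let $U_i\subset\fm/\fm^2$ be the span of
$du_1,\dotsc,du_i$, and let $\bar c$ be the reduction of $c$.

\begin{lemma}\label{lem-first-order}
\begin{enumerate}
\item[(a)] The group $S$ preserves each $U_i$, and acts trivially on
$U_i/U_{i-1}$.
\item[(b)] We have $\bar c(\gamma_n)=0$.  For $l<n$, the element
$\bar c(\gamma_l)$ lies in $U_{n-l}$ and is nonzero in
$U_{n-l}/U_{n-l-1}$.
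\end{enumerate}
\end{lemma}

\begin{proof}
For $1\leq i\leq n$, the formula for the right
unit~\cite[Section~4.3]{green} gives
\[
\eta_R(v_i)\equiv\sum_{m=1}^iv_mt_{i-m}^{p^m}\pmod{(p)+I_n^2},
\]
where $t_0=1$.  An element $g\in S$ acts on the $v_i$ through this
formula, with $t_l$ replaced by an element of $E_{|t_l|}$.  Modulo $I_n$,
that element is $\tau_l(g)u^{p^l-1}$, where $\sum^F\tau_l(g)x^{p^l}$ is
the power series of $g$ or of its inverse.  Because $j(g)\equiv1$ modulo
$I_n$, the formula with $i<n$ gives part~(a).

The formula with $i=n$ says that
\[
j(g)^{p^n-1}\equiv1+\sum_{m=1}^{n-1}\tau_{n-m}(g)^{p^m}u_m
\pmod{(p)+I_n^2} .
\]
Hence $\bar c(g)=-\sum_{m<n}\tau_{n-m}(g)^{p^m}du_m$.  We have
$\tau_l(\gamma_l)=\pm1$, and $\tau_m(\gamma_l)=0$ for $0<m<l$.  This gives
part~(b).
\end{proof}

\begin{theorem}\label{thm-nonzero}
If $p>n$, then $A(n)\neq0$.
\end{theorem}

\begin{proof}
The fundamental class of $\Gamma$ is represented in the bar complex by
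\[
\sum_{\pi\in\Sigma_n}\sgn(\pi)\,
[\gamma_{\pi(1)}|\dotsb|\gamma_{\pi(n)}] .
\]
We evaluate the cocycle of Proposition~\ref{prop-chern} on this cycle.
Its value on $[g_1|\dotsb|g_n]$ is
\[
\zeta(g_1)\;g_1\bar c(g_2)\wedge g_1g_2\bar c(g_3)\wedge\dotsb\wedge
g_1\dotsb g_{n-1}\bar c(g_n).
\]
Since $\bar c(\gamma_n)=0$, only the permutations with $\pi(1)=n$
contribute.  For each of these, Lemma~\ref{lem-first-order} shows that the
$n-1$ factors in the exterior product form a triangular basis of
$\fm/\fm^2$, and that their leading terms are unaffected by the action of
$S$.  The exterior product is therefore
\[
(-1)^{n-1}\sgn(\pi)\,\bar c(\gamma_1)\wedge\dotsb\wedge
\bar c(\gamma_{n-1}),
\]
which is nonzero.  So the $(n-1)!$ terms of the sum are all equal.
Finally, $\zeta(\gamma_n)=\pm n$.  The total is thus $n!$ times a nonzero
scalar, and this is nonzero in $k$ because $p>n$.
\end{proof}

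Lemma~\ref{lem-continuous}, Theorem~\ref{thm-nonzero} and
equation~\eqref{eq-weight} now give the following corollary, which
includes part~(1) of Theorem~\ref{main-B}.

\begin{corollary}\label{cor-nonzero}
Suppose that $p>n$ and that $M$ is sufficiently large.  If $t>0$ and
$(p-1)t\equiv1\pmod{p^M}$, then $\alpha_t^{(n)}$ has nonzero image in
$H^n(G;E_*)$.
\end{corollary}

\section{The periodic families}\label{sec-families}

All that remains is to see that our permanent cycles are not boundaries.
This follows from sparseness.

\begin{proof}[Proof of Theorem~\ref{main-B}(2)]
Choose $M$ large enough for both Theorem~\ref{main-A} and
Corollary~\ref{cor-nonzero}.  The class $qv^my$ factors through a finite
spectrum of type $n$, so its image in $\pi_*L_{n-1}S^0$ is zero.

The Adams--Novikov spectral sequence maps to the spectral
sequence~\cite{devinatz-hopkins}
\[
H^s(G;E_i)\Rightarrow\pi_{i-s}L_{K(n)}S^0 .
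\]
The image of $qv^my$ is represented by the image of
$\alpha^{(n)}_{t_0+mp^M}$, which is a nonzero class with $s=n$.  The
central subgroup $\F_p^\times\subset G$ forces $H^s(G;E_i)$ to vanish
unless $2p-2$ divides $i$.  So every nonzero differential has length at
least $2p-1$.  As $2p-1>n$, no differential can hit a class with $s=n$,
and the image of $qv^my$ is nonzero.

Since $L_{K(n)}S^0$ is $E(n)$-local, these classes are also nonzero in
$\pi_*L_nS^0$.  They lie in distinct degrees, which proves the last
sentence of the theorem.
\end{proof}

At height $3$ the work of Miller, Ravenel and Wilson lets us go below the
bound $p>n$.

\begin{corollary}\label{cor-gamma}
Let $p$ be any odd prime.  There is an $M$ such that $\gamma_t$ represents
a nonzero element of $\pi_*S^0$ for all large $t$ with
$(p-1)t\equiv1\pmod{p^M}$.
\end{corollary}

\begin{proof}
These elements are permanent cycles by Theorem~\ref{main-A}.  For odd $p$,
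all the $\gamma_t$ are nonzero in the $E_2$-term~\cite{mrw}.  They have
filtration $3$, and every Adams--Novikov differential has length at least
$2p-1\geq5$.
\end{proof}

To finish, we compare Theorem~\ref{main-A} with two cases in which the
differentials are known.  When $n=1$ and $p=2$, the theorem says that
$\alpha_t$ survives if $t$ is large and $2$-adically close to $1$.  In
fact $\alpha_t$ survives for $t\equiv1\pmod4$, while $\alpha_3$ supports a
differential~\cite[Section~5.3]{green}.  When $n=2$ and $p=3$, the $3$-adic
number $1/(p-1)$ is congruent to $5$ modulo $9$.  Behrens and
Pemmaraju~\cite{behrens-pemmaraju} showed that $\beta_t$ survives for
$t\equiv5\pmod9$, and Shimomura~\cite{shimomura} showed that it does not
survive for $t\equiv8\pmod 9$.  In both cases, then, our congruence picks
out a residue class that is known to survive, and a congruence modulo $p$
alone would not have been enough.

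\end{document}
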